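\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\SSS}{\mathcal S}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\bb}{\mathfrak b}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Bubbling along self-shrinkers and nonradial blow-up profiles for the supercritical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation $\Delta w-\frac12y\cdot\nabla w-\frac{w}{p-1}+|w|^{p-1}w=0$ in $\R^n$, whose bounded solutions are the profiles of self-similar blow-up for $u_t=\Delta u+|u|^{p-1}u$. Let $\Sigma$ be a non-degenerate homogeneous self-shrinker of mean curvature flow, of codimension $N\ge3$. For every $p$ slightly larger than $\frac{N+2}{N-2}$ we find a positive profile which decays at infinity and concentrates along $\Sigma$. This gives nonradial decaying profiles in all dimensions $n\ge4$, and sign-changing ones for $n\ge5$. For $n\ge12$ it gives positive decaying profiles above the Lepin exponent, where no radial ones exist. For the same exponents we obtain positive entire solutions of the heat equation which decay in space and time.
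\end{abstract}

\section{Introduction and statement of main results}

Let $p>1$ and $\beta=\frac1{p-1}$. The semilinear heat equation
\begin{equation}\label{heat}
u_t=\Delta u+|u|^{p-1}u,\qquad x\in\R^n,
\end{equation}
has the self-similar solution $u=(-t)^{-\beta}w(x/\sqrt{-t})$, $t<0$, whenever
\begin{equation}\label{main}
\Delta w-\tfrac12\,y\cdot\nabla w-\beta w+|w|^{p-1}w=0\quad\text{in }\R^n .
\end{equation}
We call a bounded solution of \eqref{main} a \emph{profile}. Since the work of Giga and Kohn \cite{gk}, profiles are known to describe the singularities of \eqref{heat} that form at the self-similar rate. They also proved that all profiles are constant when $(n-2)p\le n+2$.

\medskip
For $p>\frac{n+2}{n-2}$ there is a detailed theory of \emph{radial} profiles. Its threshold is the Lepin exponent
$$
p_L=1+\frac6{n-10}\quad\text{if }n\ge11,\qquad p_L=\infty\quad\text{if }n\le10 .
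$$
Positive radial profiles decaying at infinity exist for $\frac{n+2}{n-2}<p<p_L$, see \cite{troy,bq,lepin} and also \cite{crs,pq1}. Mizoguchi \cite{miz} proved that for $p>p_L$ the only positive radial profile is the constant. The same threshold governs solutions of \eqref{heat} defined for all $t\in\R$. Fila and Yanagida \cite{fy} found positive radial ones, homoclinic to zero, for $\frac{n+2}{n-2}<p<p_L$. Pol\'a\v cik and Quittner \cite{pq2} showed that for $p>p_L$ all positive bounded radial ones are stationary.

\medskip
Much less is known without radial symmetry. A radial profile in fewer variables is again a profile, and such cylinders do arise in blow-up \cite{mrs}, but they do not decay at infinity. The theory of \eqref{main} has close analogies with that of self-shrinkers of mean curvature flow \cite{www}, of which there are many nonradial examples. However, all the profiles that we are aware of are radial in some of the variables and independent of the others. This leaves two basic questions. \emph{Are there nonradial profiles which decay at infinity? Does the nonexistence theorem above $p_L$ remain true if radial symmetry is replaced by decay?} We show that the first answer is yes and the second is no.

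\medskip
The idea comes from the work of del Pino, Mahmoudi and Musso \cite{dmm} on the Lin--Ni--Takagi problem at the critical exponent of a lower dimension $N$. They place the bubble
$$
U(\xi)=\alpha\,(1+|\xi|^2)^{-\frac{N-2}2},\qquad \alpha=(N(N-2))^{\frac{N-2}4},\qquad \xi\in\R^N,
$$
along a minimal submanifold of codimension $N$. Non-degeneracy of the submanifold fixes the position of the bubble. Its width is fixed by a balance involving a curvature term, which must have the right sign. Equation \eqref{main} is variational for the weight $e^{-|y|^2/4}$, and the minimal submanifolds for this weight are the \emph{self-shrinkers}, defined by ${\bf H}+\frac12y^\perp=0$, where ${\bf H}$ is the mean curvature vector. We shall see that along them the sign condition holds automatically.

\medskip
To state the result we need some notation. Let $G$ be a closed subgroup of $O(n)$ and let $\Sigma=Gq$ be an orbit, not necessarily connected. Let $G_q$ be the isotropy group of $q$, let $E$ be the normal space to $\Sigma$ at $q$, and let $E_0\subset E$ consist of the vectors fixed by $G_q$. For small $v\in E_0$ set
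$$
\Sigma_v=G(q+v),\qquad \FF(v)=\int_{\Sigma_v}e^{-|y|^2/4}.
$$
The orbit $\Sigma$ is a self-shrinker if and only if $\nabla\FF(0)=0$. We call it \emph{non-degenerate} if in addition $D^2\FF(0)$ is invertible. Spheres, Grassmannians, certain Hopf links and their products are examples, see Section \ref{s:ex}. Finally, let
$$
\omega(\mu)=\mu\quad(N=3),\qquad \omega(\mu)=\mu^2|\log\mu|\quad(N=4),\qquad \omega(\mu)=\mu^2\quad(N\ge5).
$$

\begin{theorem}\label{t1}
Assume that the orbit $\Sigma$ is a non-degenerate self-shrinker of dimension $k\ge1$, with $N=n-k\ge3$. Then, for all small $\ve>0$ and
$$
p=\frac{N+2}{N-2}+\ve ,
$$
equation \eqref{main} has a positive $G$-invariant solution $w_\ve$ such that, as $\ve\to0$,
\begin{equation}\label{shape}
|w_\ve(y)|=\mu^{-\frac{N-2}2}\Big[U\Big(\frac{\dist(y,\Sigma_v)}\mu\Big)+o(1)\Big]\quad\text{uniformly in }\R^n .
\end{equation}
Here $v\to0$ and $\omega(\mu)/\ve\to\Lambda$, for a constant $\Lambda>0$ depending on $\Sigma$. Besides,
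\begin{equation}\label{meas}
|w_\ve|^{p+1}dy\rightharpoonup S_N\,\mathcal H^k|_\Sigma,\qquad S_N=\int_{\R^N}U^{\frac{2N}{N-2}},
\end{equation}
and there is $R_0>0$ such that
\begin{equation}\label{decay}
\sup_{|y|\ge R_0}|y|^{\frac2{p-1}}|w_\ve(y)|\to0 .
\end{equation}
Assume moreover that $N\ge4$, and let $\sigma:G\to\{\pm1\}$ be a nontrivial continuous homomorphism which is trivial on $G_q$. Then there is also a sign-changing solution with $w_\ve(gy)=\sigma(g)w_\ve(y)$ satisfying \eqref{shape}--\eqref{decay}.
\end{theorem}

\begin{corollary}\label{c1}
Let $3\le N<n$ and $p=\frac{N+2}{N-2}+\ve$.
\begin{enumerate}
\item[(i)] For all small $\ve>0$ there is a positive nonradial profile which decays at infinity.
\item[(ii)] Let $N\ge4$ and $\ell\ge1$. For all small $\ve>0$ there are at least $\ell$ positive and $\ell$ sign-changing decaying profiles, no two of them related by an orthogonal transformation.
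\end{enumerate}
These exponents satisfy $p>p_L$ whenever $2n\ge3N+14$.
\end{corollary}

Thus positive decaying profiles exist above the Lepin exponent in every dimension $n\ge12$. For $n\ge13$ their number tends to infinity as $p\downarrow3$, although none of them can be radial. The Liouville theorem of \cite{pq2} is also specific to radial solutions, even within the class of decaying ones.

\begin{theorem}\label{t2}
Let $3\le N<n$ and $p=\frac{N+2}{N-2}+\ve$, with $\ve>0$ small. Then \eqref{heat} has a solution in $\R^n\times\R$ such that
$$
0<u(x,t)\le C\,(1+|t|+|x|^2)^{-\frac1{p-1}} .
$$
\end{theorem}

Bubbling along submanifolds for exponents close to a higher critical one was introduced in \cite{dmpa}. It was carried out on closed manifolds in \cite{dpv,demm}, and under symmetry assumptions in \cite{gmp}. For \eqref{heat}, type II blow-up along a circle or a shrinking sphere, at exactly such an exponent, appears in \cite{dmw,dlmwz}. Those solutions are not self-similar.

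Our results have two limitations. We only treat homogeneous self-shrinkers. This removes the resonance phenomenon of \cite{dmm}, and it is why all small $\ve$ are allowed. Also, $p$ must lie in a small interval to the right of one of the numbers $\frac{N+2}{N-2}$, and we make no claim for other exponents.

\medskip
Let us describe the proof. We substitute a bubble of width $\mu$, centered on $\Sigma_v$, into \eqref{main}, and project the error onto the kernel of the linearized operator. The translation modes give $\nabla\FF(v)\approx0$. The dilation mode gives, for $N\ge5$,
$$
\mu^2\Big[\Big(\frac12+\frac{|A|^2}N\Big)\int Z_0^2+\frac{N-2}{2N}\,|A|^2\int U^2\Big]\approx\frac{(N-2)^2}{4N}\,S_N\,\ve .
$$
Here $A$ is the second fundamental form of $\Sigma$, and $Z_0$ generates the dilations of $U$. The bracket is positive, so this relation determines $\mu$. For $N=3$ the bracket is replaced by the regular part of a Green function, whose positivity follows from the self-shrinker equation. The remainder is controlled in weighted uniform norms, in the manner of \cite{dfm}.

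Section 2 contains the geometry and the examples. In Section 3 we write the equation in Fermi coordinates. Section 4 is devoted to the approximate solution and Section 5 to the linear theory. The results are proved in Section 6. The lemma needed for $N=3$ is proved in the Appendix.

\section{Geometric setting}

\subsection{Notation and conventions}

We write
$$
m=\frac{N-2}2,\quad p_0=\frac{N+2}{N-2},\quad p=p_0+\ve,\quad f(s)=|s|^{p-1}s,\quad \LL=\Delta-\tfrac12y\cdot\nabla .
$$
Thus $N=2m+2=m(p_0+1)$ and $m(p_0-1)=2$, and $\beta$ increases to $m/2$ as $\ve\to0$. We identify $E$ with $\R^N$ in such a way that the first $l$ coordinates span $E_0$.

Both parts of Theorem \ref{t1} are proved together. For the positive solution, and so always when $N=3$, we take $\sigma\equiv1$. A function is called \emph{symmetric} if $u(gy)=\sigma(g)u(y)$ for all $g\in G$. Constants $C,c>0$ are independent of $\ve$ and of the parameters $\mu,v$ introduced below, and all $o(\cdot)$ terms are uniform in these parameters.

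\subsection{Fermi coordinates near the orbits}

By the slice theorem, the point $q_v=q+v$ has isotropy group $G_q$ when $v\in E_0$ is small. Hence $\Sigma_v$ is a smooth family of embedded submanifolds. Let $I_v$ be the isometric part of the orthogonal projection of $E$ onto the normal space to $\Sigma_v$ at $q_v$. It is smooth in $v$ and commutes with $G_q$, and $I_0$ is the identity.

Fix $r_0\in(0,\frac14)$ so small that $d=\dist(\cdot,\Sigma_v)<4r_0$ defines a regular tubular neighborhood for all small $v$. Its points are $g(q_v+I_vx)$, with $g\in G$, $x\in E$ and $d=|x|$. Invariant functions on the tube, and likewise symmetric ones, correspond to $G_q$-invariant functions of $x$, and we use the same letter for both. Functions of $x$ will be extended to the tube as symmetric functions, except for weights, potentials and barriers, which are extended as invariant functions.

Let $A^v_x$ be the shape operator of $\Sigma_v$ at $q_v$ in the direction $I_vx$, so that ${\rm tr}\,A_x^v={\bf H}\cdot I_vx$. For invariant $u$ supported in the tube, the tube formula reads
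\begin{equation}\label{tube}
\int u\,e^{-|y|^2/4}dy=\FF(v)\int u\,J\,dx,\qquad J(x)=\det(I-A^v_x)\,e^{-\frac12q_v\cdot I_vx-\frac14|x|^2}.
\end{equation}
Expanding the logarithm of the determinant gives
\begin{equation}\label{J}
x\cdot\nabla\log J=b_v\cdot x+\varkappa_v(x),\qquad \varkappa_v(x)=-|A^v_x|^2-\tfrac12|x|^2+O(|x|^3),
\end{equation}
where $I_vb_v=-({\bf H}+\frac12q_v)$. Since $J$ is $G_q$-invariant, $b_v\in E_0$. By the first variation formula, $\partial_e\log\FF(v)=I_vb_v\cdot e$ for $e\in E_0$. Therefore $\Sigma$ is a self-shrinker exactly when $\nabla\FF(0)=0$. Under the assumptions of Theorem \ref{t1},
\begin{equation}\label{b}
b_v=Bv+O(|v|^2),\qquad B=D^2\log\FF(0)\ \text{ invertible}.
\end{equation}

\subsection{Examples of non-degenerate self-shrinkers}\label{s:ex}

\begin{lemma}\label{l:ex}
For $i=1,\dots,l$ let $\Sigma^i=G^iq^i\subset\R^{n_i}$ be an orbit of dimension $k_i\ge1$ with $|q^i|^2=2k_i$. Assume that the multiples of $q^i$ are the only normal vectors at $q^i$ fixed by the isotropy group. Then, for any $j\ge0$,
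$$
\Sigma^1\times\dots\times\Sigma^l\times\{0\}\subset\R^{n_1+\dots+n_l+j}
$$
is a non-degenerate self-shrinker for the group $G^1\times\dots\times G^l\times O(j)$.
\end{lemma}

\begin{proof}
The space $E_0$ is spanned by $q^1,\dots,q^l$, so the orbits $\Sigma_v$ are obtained by changing the radii $r_i$ of the factors. Up to a constant, $\log\FF=\sum_i(k_i\log r_i-r_i^2/4)$. At $r_i^2=2k_i$ its gradient vanishes and its Hessian is $-I$.
\end{proof}

The following factors are allowed.

(a) The round sphere $S^k(\sqrt{2k})\subset\R^{k+1}$, with the group $O(k+1)$.

(b) A real Grassmannian, realized as a conjugacy class of traceless symmetric matrices with two distinct eigenvalues. The first new case is the Veronese surface in $\R^5$, of codimension $3$.

(c) A Hopf link $\Gamma_K\subset S^3(\sqrt2)\subset\mathbb C^2$ with $K\ge3$ components. Let $D_K\subset SO(3)=PU(2)$ be the dihedral group of order $2K$, and let $G$ be its preimage in $U(2)$. Choose $q$ so that $[q]\in\mathbb{CP}^1$ lies on one of the $K$ axes of order two in the equatorial plane. Then $Gq$ consists of $K$ Hopf circles. The isotropy group of $q$ contains the map which fixes $\mathbb Cq$ and equals $-1$ on its orthogonal complement, so $E_0=\R q$. If $K$ is even, $D_K$ has a character equal to $-1$ on the rotation of order $K$ and to $1$ on the half-turn fixing $[q]$. It defines a nontrivial $\sigma$ which is trivial on $G_q$.

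\section{The equation in Fermi coordinates}

\begin{lemma}\label{l:lap}
For invariant or symmetric $u$ we have in the tube
$$
\LL u=J^{-1}{\rm div}_x(J\,a\,\nabla_xu),
$$
where the symmetric matrix $a$ is smooth in $(v,x)$ and satisfies $a=I+O(|x|^2)$ and $a\,x=x$. In particular
\begin{equation}\label{gen}
|\LL u-\Delta_xu|\le C|x|^2|D_x^2u|+C(|v|+|x|)\,|\nabla_xu| .
\end{equation}
If $u$ depends only on $r=|x|$, then
\begin{equation}\label{rad}
\LL u=\Delta_xu+\big(b_v\cdot x+\varkappa_v(x)\big)\frac{u'(r)}r .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be an ${\rm Ad}\,G_q$-invariant complement of the Lie algebra of $G_q$ in that of $G$. At $y=q_v+I_vx$ write $\nabla u=I_v\nabla_xu+\tau$, with $\tau$ tangent to $\Sigma_v$ at $q_v$. For $X\in\mathfrak p$ we have $\nabla u\cdot Xy=0$, that is,
$$
\tau\cdot(Xq_v+XI_vx)=-I_v\nabla_xu\cdot XI_vx .
$$
The vectors $Xq_v$ span the tangent space. Hence, if $r_0$ is small, $\tau=\Xi(x)\nabla_xu$ with $\Xi$ smooth, equivariant and $O(|x|)$. Since $X$ is skew-symmetric, $\Xi(x)x=0$. So $\nabla u\cdot\nabla\tilde u=\nabla_xu\cdot a\nabla_x\tilde u$ with $a=I+\Xi^T\Xi$. The formula for $\LL$ follows from \eqref{tube} by integrating by parts against test functions with the same symmetry. Then \eqref{gen} and \eqref{rad} follow from \eqref{J} and \eqref{b}.
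\end{proof}

For $\mu>0$, the substitution $w=\mu^{-2\beta}u$ turns \eqref{main} into
\begin{equation}\label{S}
\SSS(u):=\mu^2(\LL-\beta)u+f(u)=0 .
\end{equation}
We set $\xi=x/\mu$. From now on $U$, $\nabla U$ and the functions
$$
Z_0=-mU-\xi\cdot\nabla U,\qquad Z_j=\partial_jU\quad(1\le j\le l)
$$
are evaluated at $\xi$. Recall that $\Delta U+U^{p_0}=0$.

The solutions of $\Delta\phi+p_0U^{p_0-1}\phi=0$ in $\R^N$ with $\nabla\phi\in L^2$ and $\phi\to0$ at infinity are the linear combinations of $Z_0,\partial_1U,\dots,\partial_NU$, see \cite{rey,be}. The condition on $\nabla\phi$ is automatic. Indeed, $\phi$ is the Newtonian potential of $p_0U^{p_0-1}\phi$, and iterating this formula gives $\phi=O(|\xi|^{2-N})$. The $G_q$-invariant solutions are thus spanned by $Z_0,\dots,Z_l$.

Since $Z_0$ is the derivative of $\tau^{-m}U(\xi/\tau)$ at $\tau=1$, we have $s\int U^{s-1}Z_0=(N-ms)\int U^s$ whenever $2ms>N$. We take $s=p_0$ and $s=2$, and we differentiate at $s=p_0+1$, to get
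\begin{equation}\label{id}
\begin{gathered}
p_0\int U^{p_0-1}Z_0=m\int U^{p_0},\qquad \int UZ_0=\int U^2\quad(N\ge5),\\
\int U^{p_0}\log U\,Z_0=-c_*,\qquad c_*:=\frac{m^2}N\,S_N .
\end{gathered}
\end{equation}

Let $\mathcal X$ be the space of bounded continuous symmetric functions on $\R^n$. We use the weight and the norms
$$
\rho=1+\frac{\min\{d,1\}}\mu,\qquad \|\phi\|_*=\sup\rho^m|\phi|,\qquad \|h\|_{**}=\sup\rho^{m+2}|h| .
$$
In the tube $\rho=1+|\xi|$, and $\rho$ is comparable to $1/\mu$ for $d\ge r_0$. We also write
$$
\langle u,\tilde u\rangle=\int_{|\xi|<4r_0/\mu}u\,\tilde u\,J(\mu\xi)\,d\xi .
$$
The operator $\LL$ is symmetric for this product if one factor has compact support in the tube. Integrals in $d\xi$ of powers of $\rho$ are taken over the same ball. Note that
\begin{equation}\label{om}
J(\mu\xi)=1+O(\mu\rho),\qquad \mu^2\int\rho^{-4m}d\xi\le C\omega(\mu).
\end{equation}

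We shall use the following comparison principle in unbounded sets.

\begin{lemma}\label{l:mp}
Let $D\subset\R^n$ be open and $P=\beta-\LL-c(y)$, where $c$ is bounded and $c\le\beta$ for large $|y|$. Assume that a bounded smooth function $\bb$ satisfies $\inf_D\bb>0$ and $\inf_DP\bb>0$. If $\phi\in W^{2,n}_{loc}(D)\cap C(\overline D)$ is bounded, $P\phi\ge0$ in $D$ and $\phi\ge0$ on $\partial D$, then $\phi\ge0$ in $D$.
\end{lemma}

\begin{proof}
The function $P|y|^2=(1+\beta-c)|y|^2-2n$ is bounded below. So $\bb_1=|y|^2+C\bb$ satisfies $P\bb_1>0$ for a large $C$. The quotient $\phi/\bb_1$ tends to zero at infinity. It is a supersolution for an elliptic operator with zeroth order coefficient $P\bb_1/\bb_1>0$, so it cannot have a negative minimum.
\end{proof}

Taking $c=0$ and $\bb=1$, and exhausting $\R^n$ by balls, we see that $\beta-\LL$ has a bounded inverse on $\mathcal X$. For $\gamma>0$,
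\begin{equation}\label{pow}
(\beta-\LL)|y|^{-\gamma}=\big(\beta-\tfrac\gamma2+O(|y|^{-2})\big)|y|^{-\gamma}.
\end{equation}
Hence, if $h$ is supported in a fixed ball, $|(\beta-\LL)^{-1}h|\le C\|h\|_\infty|y|^{-\beta}$ for large $|y|$. Together with local elliptic estimates, this shows that $(\beta-\LL)^{-1}$ is compact on such functions.

Fix a smooth cut-off $\chi=\chi(d)$ with values in $[0,1]$, equal to $1$ for $d\le r_0$ and to $0$ for $d\ge2r_0$.

\begin{lemma}\label{l:bar}
There are $C_1,c_1>0$ such that $\bb=\mu^m(\chi d^{-m}+C_1)$ is comparable to $\rho^{-m}$ on $\{d\ge\mu\}$, and satisfies there
$$
\mu^2(\beta-\LL)\bb-c_1\rho^{-2}\bb\ge c\,\rho^{-m-2}.
$$
\end{lemma}

\begin{proof}
We have $-\Delta_xr^{-m}=m^2r^{-m-2}$. So \eqref{rad} gives $(\beta-\LL)(\chi d^{-m})\ge\frac{m^2}2\chi d^{-m-2}-C$. Choose $C_1$ with $\beta C_1\ge C+1$, and then $c_1$ small.
\end{proof}

\section{Construction of the approximate solution}

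Let $\Lambda>0$ be a constant, to be fixed in \eqref{Lam}. The parameters will range in the set
\begin{equation}\label{adm}
\frac\Lambda2\le\frac{\omega(\mu)}\ve\le2\Lambda,\qquad v\in E_0,\quad |v|\le\mu^{1-\frac1N},
\end{equation}
with $\mu$ small. We abbreviate $\omega=\omega(\mu)$. Define
$$
R=\mu^2(\LL-\beta)(\chi U)+\chi U^{p_0}-\mu\chi\,b_v\cdot\nabla U .
$$
This function vanishes for $d\ge2r_0$. By \eqref{rad},
\begin{equation}\label{R}
R=\mu^2\Big[\frac{\varkappa_v(x)}{|x|^2}\,\xi\cdot\nabla U-\beta U\Big]\ \text{ for }d\le r_0,\qquad |R|\le C\mu^2\rho^{-2m}\ \text{ everywhere}.
\end{equation}
When $N=3$ this error decays too slowly and has to be removed. We take
$$
V=\chi U\quad(N\ge4),\qquad V=\chi U+\mu\psi,\quad \psi=\mu^{-3}(\beta-\LL)^{-1}R\quad(N=3).
$$

\begin{lemma}\label{l:psi}
Let $N=3$. Then $|\psi|\le C$ in $\R^n$. In Fermi coordinates, $|\psi(x)-\psi(0)|\le C|x|^{5/6}$ for $|x|\le r_0$, and $\psi(0)=\mathfrak a+o(1)$. The constant $\mathfrak a$ is positive and does not depend on $\Lambda$.
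\end{lemma}

The proof is given in the Appendix. In all dimensions we get $|V|\le C\rho^{-2m}$ and
\begin{equation}\label{SV}
\SSS(V)=\mu\chi\,b_v\cdot\nabla U+F+R\,{\bf 1}_{N\ge4},\qquad F=f(V)-\chi U^{p_0}.
\end{equation}
Let us also introduce the potential $\WW=p_0\chi U^{p_0-1}$ and the number
$$
\eta=\mu\quad(N=3,4),\qquad \eta=\mu^{3/2}\quad(N=5),\qquad \eta=\mu^{2-\frac1N}\quad(N\ge6).
$$

\begin{lemma}\label{l:err}
We have $\|\SSS(V)\|_{**}\le C\eta$ and $|f'(V)-\WW|\le C\omega\rho^{-2}$.
\end{lemma}

\begin{proof}
For $d\le r_0$ we have
$$
|U^p-U^{p_0}|\le C\ve\rho^{-N-1},\qquad |pU^{p-1}-p_0U^{p_0-1}|\le C\ve\rho^{-3}.
$$
If $N=3$, replacing $U$ by $V$ changes these differences by $O(\mu\rho^{-4})$ and $O(\mu\rho^{-3})$ respectively. For $d\ge r_0$ we have $|F|\le C\mu^{N+2}$ and $f'(V)+\WW\le C\mu^4$. This proves the second estimate, and also
\begin{equation}\label{F}
|F|\le C\omega\rho^{-N}.
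\end{equation}
So $\|F\|_{**}\le C\omega\le C\eta$. By \eqref{R}, $\|R\|_{**}\le C\mu^{\min\{m,2\}}$, which is $O(\eta)$ for $N\ge4$. The first term in \eqref{SV} is $O(\mu^{2-1/N}\rho^{-2m-1})$. Its norm is $O(\mu^{2-1/N})$ for $N\ge4$ and $O(\mu^{7/6})$ for $N=3$.
\end{proof}

Next we compute the projections of the error. The quantity $|A|^2$ is constant on $\Sigma$, and we define
$$
\Theta=\begin{cases}
\frac12\,\mathfrak a\int U^5,&N=3,\\[1mm]
8\pi^2(1+|A|^2),&N=4,\\[1mm]
\big(\frac12+\frac{|A|^2}N\big)\int Z_0^2+\frac{m|A|^2}N\int U^2,&N\ge5 .
\end{cases}
$$
In each case $\Theta>0$, and we fix
\begin{equation}\label{Lam}
\Lambda=c_*/\Theta .
\end{equation}

\begin{lemma}\label{l:proj}
For $1\le j\le l$,
$$
\langle\SSS(V),\chi Z_0\rangle=\Theta\omega-c_*\ve+o(\omega),\qquad
\langle\SSS(V),\chi Z_j\rangle=\mu\,(Bv)_j\int Z_1^2+o(\mu^{2-\frac1N}).
$$
\end{lemma}

\begin{proof}
{\bf Projection onto $Z_0$.} The function $\chi^2Z_0\,b_v\cdot\nabla U$ is odd. By \eqref{om}, the first term of \eqref{SV} therefore contributes $O(|v|\omega)$.

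As $\ve\to0$, for fixed $\xi$ we have $\ve^{-1}(U^p-U^{p_0})\to U^{p_0}\log U$. If $N=3$ we also have $\mu^{-1}(f(V)-U^p)\to5\mathfrak aU^4$. By \eqref{F}, dominated convergence and \eqref{id},
$$
\langle F,\chi Z_0\rangle=-c_*\ve+\Theta\omega\,{\bf 1}_{N=3}+o(\omega).
$$

It remains to treat $R$ for $N\ge4$. Put $Q(\xi)=|A^0_\xi|^2|\xi|^{-2}+\frac12$. By \eqref{J} and \eqref{R}, for $d\le r_0$,
$$
RJ=-\mu^2\Big[Q\,\xi\cdot\nabla U+\frac m2U\Big]+O\big(\mu^2(|v|+\ve+\mu\rho)\rho^{-2m}\big).
$$
The terms with $|v|+\ve$ contribute $o(\omega)$, by \eqref{om}. The term with $\mu\rho$ and the region $d\ge r_0$ contribute $O(\mu^2)$ if $N=4$, and $O(\mu^3|\log\mu|)$ if $N\ge5$. Both are $o(\omega)$. The spherical mean of $Q$ is $\frac12+|A|^2/N$, and $-\xi\cdot\nabla U=Z_0+mU$. Hence
$$
\langle R,\chi Z_0\rangle=\mu^2\int_{|\xi|<r_0/\mu}\Big[\frac12Z_0^2+\frac{|A|^2}N(Z_0+mU)Z_0\Big]d\xi+o(\omega).
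$$
For $N\ge5$ this equals $\Theta\omega+o(\omega)$, by \eqref{id}. For $N=4$, both $U$ and $Z_0$ equal $\sqrt8\,|\xi|^{-2}+O(|\xi|^{-4})$ at infinity. Since $|S^3|=2\pi^2$, we reach the same conclusion.

\medskip
{\bf Projection onto $Z_j$.} By dominated convergence and \eqref{b}, the first term of \eqref{SV} contributes $\mu(Bv)_j\int Z_1^2+o(\mu|v|)$. If $N\ge4$, then \eqref{R} and \eqref{F} show that the other two terms contribute $O(\omega)=O(\mu^2|\log\mu|)$.

Let $N=3$. For $d\le r_0$, Lemma \ref{l:psi} gives
$$
F=F_0+O\big(\mu^{11/6}\rho^{-4+5/6}\big),\qquad F_0=f(U+\mu\psi(0))-U^{p_0}=O(\mu\rho^{-4}).
$$
Here $F_0$ is radial and $Z_j$ is odd, so by \eqref{om} $F_0$ contributes $O(\mu^2)$. The region $d\ge r_0$ contributes $O(\mu^4)$. The total is $O(\mu^{11/6})=o(\mu^{5/3})$.
\end{proof}

\section{The linear problem}

Let $L\phi=\mu^2(\LL-\beta)\phi+\WW\phi$. The functions $\chi Z_j$ are approximate elements of its kernel.

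\begin{lemma}\label{l:ker}
For $1\le j\le l$,
$$
\int\rho^{-m}|L(\chi Z_0)|\,d\xi\le C\mu^{\min\{m,3/2\}},\qquad \int\rho^{-m}|L(\chi Z_j)|\,d\xi\le C\mu^{3/2}.
$$
\end{lemma}

\begin{proof}
By \eqref{gen}, $|L(\chi Z_0)|\le C(\mu|v|\rho^{-2m-1}+\mu^2\rho^{-2m})$. For $Z_j$ there is an extra factor $\rho^{-1}$. So the first integral is bounded by
$$
C\int_1^{2/\mu}\big(\mu^{2-\frac1N}s^{-m}+\mu^2s^{1-m}\big)\,ds ,
$$
and the second by the same expression with an extra factor $s^{-1}$. Both estimates follow.
\end{proof}

Fix a smooth radial function $\zeta\ge0$, $\zeta\not\equiv0$, supported in $\{|\xi|<1\}$, and let $Y_j=\zeta Z_j$ for $0\le j\le l$. As $\ve\to0$, the matrix $\langle Y_j,\chi Z_i\rangle$ tends to a positive diagonal matrix. Consider the problem
\begin{equation}\label{lin}
L\phi=h+\sum_{j=0}^lc_jY_j\ \text{ in }\R^n,\qquad \int\phi\,Y_j\,d\xi=0\quad(0\le j\le l).
\end{equation}

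\begin{lemma}\label{l:lin}
For small $\ve$ and every $h\in\mathcal X$, problem \eqref{lin} has a unique solution $(\phi,c)\in\mathcal X\times\R^{l+1}$. It satisfies $\|\phi\|_*\le C\|h\|_{**}$.
\end{lemma}

\begin{proof}
Solutions are understood to belong to $W^{2,s}_{loc}$ for all $s<\infty$.

\medskip
{\bf Step 1.} We test the equation against $\chi Z_i$. The function $\rho^{-m-2}Z_i$ is integrable, because $3m+2>N$. So Lemma \ref{l:ker} gives
\begin{equation}\label{cj}
|c|\le C\|h\|_{**}+o(1)\|\phi\|_* .
\end{equation}

{\bf Step 2.} Since $\WW\le C\rho^{-4}$, we can fix $M>1$ such that $\WW\le c_1\rho^{-2}$ for $d\ge M\mu$. In that region $Y_j=0$, and $-L\bb\ge c\rho^{-m-2}$ by Lemma \ref{l:bar}. Comparing $\pm\phi$ with a multiple of $\bb$ through Lemma \ref{l:mp}, we obtain
\begin{equation}\label{inner}
\|\phi\|_*\le C\Big(\sup_{|\xi|\le M}|\phi|+\|h\|_{**}\Big).
\end{equation}

{\bf Step 3.} Suppose that the estimate fails. Then along a sequence $\ve\to0$ there are solutions with $\|\phi\|_*=1$ and $\|h\|_{**}\to0$. By \eqref{cj}, $c\to0$. By \eqref{gen} and elliptic estimates, a subsequence of the functions $\phi$ converges locally uniformly in the variable $\xi$. The limit $\phi_\infty$ is $G_q$-invariant and satisfies
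$$
\Delta\phi_\infty+p_0U^{p_0-1}\phi_\infty=0,\qquad |\phi_\infty|\le(1+|\xi|)^{-m},\qquad \int\phi_\infty\,\zeta Z_j=0 .
$$
So $\phi_\infty$ is a combination of $Z_0,\dots,Z_l$, and the last conditions force $\phi_\infty=0$. This contradicts \eqref{inner}.

\medskip
{\bf Step 4.} Applying $(\beta-\LL)^{-1}$, we write \eqref{lin} as an equation in $\mathcal X\times\R^{l+1}$. Since $\WW$ has compact support, the operator in this equation is the identity plus a compact operator. It is injective by Step 3 and \eqref{cj}, hence invertible.
\end{proof}

\section{Proof of the results}

\subsection{Proof of Theorem \ref{t1}}

We look for a solution $u=V+\phi$ of \eqref{S}. We have
$$
\SSS(V+\phi)=\SSS(V)+L\phi+\NN(\phi),\qquad \NN(\phi)=f(V+\phi)-f(V)-\WW\phi .
$$

{\bf Step 1. The projected problem.} Let $\vartheta=\min\{p_0-1,1\}$, and suppose that $\|\phi\|_*\le\delta\le1$. The difference $|f'(V+\phi)-f'(V)|$ is at most $C|\phi|^{p-1}$ if $p\le2$, and at most $C(|V|+|\phi|)^{p-2}|\phi|$ if $p\ge2$. Since $m(p-1)\ge2$, it is at most $C\delta^\vartheta\rho^{-2}$ in both cases. With Lemma \ref{l:err} we get, in the ball of radius $\delta$,
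$$
\|\NN(\phi_1)-\NN(\phi_2)\|_{**}\le C(\delta^\vartheta+\omega)\|\phi_1-\phi_2\|_* .
$$
We take for $\delta$ a large multiple of $\eta$. Lemmas \ref{l:err} and \ref{l:lin} and the contraction principle then give $\phi\in\mathcal X$ and $c\in\R^{l+1}$ with
\begin{equation}\label{proj}
\SSS(V+\phi)=\sum_{j=0}^lc_jY_j,\qquad \|\phi\|_*\le C\eta .
\end{equation}
For fixed $\ve$, our norms are equivalent to the uniform norm. In that norm $V$, $\SSS(V)$, $\WW$, $Y_j$ and the functionals in \eqref{lin} depend continuously on $(\mu,v)$. Hence so do $\phi$ and $c$.

We also have $\|\NN(\phi)\|_{**}\le C(\eta^{1+\vartheta}+\omega\eta)$. This is $O(\mu^2)$ for $N=3,4$ and $O(\mu^3)$ for $N=5$. For $N\ge6$ it is $o(\mu^2)$, because $1+\vartheta=p_0$ and $(2-\frac1N)p_0>2$. In all cases
\begin{equation}\label{Nest}
\|\NN(\phi)\|_{**}=O(\mu^2)\quad\text{and}\quad\|\NN(\phi)\|_{**}=o(\omega).
\end{equation}

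{\bf Step 2. Choice of the parameters.} By \eqref{proj}, $c=0$ if and only if all the numbers
$$
\Pi_i=\langle\SSS(V+\phi),\chi Z_i\rangle=\langle\SSS(V),\chi Z_i\rangle+\langle\phi,L(\chi Z_i)\rangle+\langle\NN(\phi),\chi Z_i\rangle
$$
vanish. By Lemma \ref{l:ker}, the middle term is $O(\eta\mu^{\min\{m,3/2\}})=o(\omega)$ for $i=0$, and $O(\mu^{5/2})$ for $i\ge1$. The last term is controlled by \eqref{Nest}.

Write $\omega(\mu)=\lambda\ve$ and $v=\mu^{1-1/N}e$. Since $\omega$ is increasing near $0$, the set \eqref{adm} is parametrized by $\lambda\in[\Lambda/2,2\Lambda]$ and $|e|\le1$. By Lemma \ref{l:proj},
$$
\Big(\ve^{-1}\Pi_0,\ \mu^{-2+\frac1N}(\Pi_1,\dots,\Pi_l)\Big)\longrightarrow\Big(\Theta\lambda-c_*,\ Be\int Z_1^2\Big)
$$
uniformly in $(\lambda,e)$. The limit is an invertible affine map which vanishes at the interior point $(\Lambda,0)$. By Brouwer degree, for each small $\ve$ there are parameters for which $c=0$, and $\lambda\to\Lambda$. With this choice $w_\ve=\mu^{-2\beta}(V+\phi)$ is a classical solution of \eqref{main}.

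\medskip
{\bf Step 3. Shape and sign.} Since $\ve|\log\mu|\to0$, we have $\mu^{-2\beta}=\mu^{-m}(1+o(1))$, and \eqref{shape} follows. Moreover $|w_\ve|^{p+1}=(1+o(1))\mu^{-N}|u|^{p+1}$. For bounded sets $D$,
$$
\mu^{-N}\int_D|\phi|^{p+1}dy\le C\eta^{p+1}|\log\mu|\to0 .
$$
When $N=3$, the corresponding integral of $\mu\psi$ is $O(\mu^3)$. So \eqref{meas} follows from \eqref{tube} applied to the term $\chi U$.

If $\sigma$ is nontrivial, $w_\ve$ changes sign by symmetry. Let $\sigma\equiv1$. We have $|u|^{p-1}\le C\rho^{-4}+o(1)\rho^{-2}$. Thus $|u|^{p-1}\le c_1\rho^{-2}$ for $d\ge M\mu$, with $M$ large and fixed. For $d\le M\mu$ we have $u=U+o(1)>0$. In the complement we apply Lemmas \ref{l:bar} and \ref{l:mp} to the operator $\beta-\LL-\mu^{-2}|u|^{p-1}$, which annihilates $u$. This gives $u\ge0$, and then $u>0$ by the strong maximum principle.

\medskip
{\bf Step 4. Decay.} Outside the tube, $|w_\ve|\le\delta_\ve:=C(\mu^m+\eta)\to0$. There we use Lemma \ref{l:mp}, with $\bb=1$, for the operator $P=\beta-\LL-|w_\ve|^{p-1}$. We may assume that $|w_\ve|^{p-1}\le\beta/2$. By \eqref{pow}, $P|y|^{-\beta/2}>0$ outside a fixed ball. Hence $|w_\ve|\le C\delta_\ve|y|^{-\beta/2}$ there, and $|w_\ve|^{p-1}\le C|y|^{-1/2}$. Using \eqref{pow} again,
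$$
P\big(|y|^{-2\beta}-|y|^{-2\beta-\frac14}\big)\ge\tfrac18|y|^{-2\beta-\frac14}-C|y|^{-2\beta-\frac12}>0
$$
for $|y|\ge R_0$, with $R_0$ large and independent of $\ve$. A second comparison gives $|w_\ve|\le C\delta_\ve|y|^{-2\beta}$ for $|y|\ge R_0$. This is \eqref{decay}. \qed

\subsection{Proof of Corollary \ref{c1}}

Let $k=n-N$. For (i), apply Theorem \ref{t1} to $S^k(\sqrt{2k})\times\{0\}\subset\R^{k+1}\times\R^{N-1}$. By \eqref{shape}, the solution is not radial.

For (ii), take $K=4,6,\dots,2\ell+2$ and
\begin{align*}
\Sigma&=\Gamma_K\times\{0\}\subset\R^4\times\R^{N-3}&&\text{if }k=1,\\
\Sigma&=\Gamma_K\times S^{k-1}\big(\sqrt{2k-2}\big)\times\{0\}\subset\R^4\times\R^k\times\R^{N-4}&&\text{if }k\ge2 .
\end{align*}
By Lemma \ref{l:ex} and example (c), each of these sets gives a positive profile and a sign-changing one. Suppose that two profiles with different $K$ were related by orthogonal maps along a sequence $\ve\to0$. By \eqref{meas} and the compactness of $O(n)$, the two sets $\Sigma$ would be congruent. But they have different numbers of components.

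Finally, $\frac{N+2}{N-2}\ge p_L$ is equivalent to $2n\ge3N+14$. \qed

\subsection{Proof of Theorem \ref{t2}}

Following the strategy of \cite{fy}, we connect a profile to zero in similarity variables and then continue the solution past $t=0$. Let $w=w_\ve$ be the profile of Corollary \ref{c1}(i). The change of variables
\begin{equation}\label{sim}
u(x,t)=(-t)^{-\beta}z\big(x/\sqrt{-t},-\log(-t)\big)
\end{equation}
turns \eqref{heat}, for $t<0$ and $u\ge0$, into $z_s=\LL z-\beta z+z^p$.

The only steady states with $0\le\tilde w\le w$ are $0$ and $w$. Indeed, the gradients of bounded steady states grow at most linearly. So we may integrate by parts to get
$$
\int w\tilde w\,(w^{p-1}-\tilde w^{p-1})\,e^{-|y|^2/4}dy=0 ,
$$
and by the strong maximum principle either $\tilde w\equiv0$ or $\tilde w>0$.

For $\frac12<\theta<1$ the function $\theta w$ is a supersolution. The solution $z_\theta$ with initial datum $\theta w$ therefore decreases in $s$. Its limit is a steady state below $\theta w$, that is, zero. Choose $s_\theta$ with $z_\theta(0,s_\theta)=w(0)/2$. By continuous dependence on the data, $s_\theta\to\infty$ as $\theta\to1$. Along a subsequence, $z_\theta(y,s+s_\theta)$ converges to a solution $z$ on $\R^n\times\R$. It is nonincreasing in $s$ and satisfies $0<z\le w$ and $z(0,0)=w(0)/2$.

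As before, $z\to0$ when $s\to+\infty$. The convergence is uniform, since $w$ decays at infinity. Comparison with solutions of $z'=-\beta z+z^p$ then gives $z\le Ce^{-\beta s}$ for $s\ge0$. Thus the function $u$ in \eqref{sim} is bounded on $\R^n\times(-\infty,0)$, and it extends smoothly to $t=0$. From $z\le w$ and \eqref{decay},
$$
u\le C(1+|t|+|x|^2)^{-\beta}\quad(t\le0),\qquad u(x,0)\le\delta_\ve'\,|x|^{-2\beta},\quad \delta_\ve'\to0 .
$$

To continue $u$, let $\tau=n-2-2\beta$, which is larger than $m$. For $c>0$ the function $\varphi=(c+\tau t+|x|^2)^{-\beta}$ satisfies $\varphi_t-\Delta\varphi\ge\beta\tau\varphi^p$. So $(\beta\tau)^\beta\varphi$ is a supersolution of \eqref{heat}. It lies above $u$ at $t=0$, provided that $\delta_\ve'\le(\beta\tau/2)^\beta$ and $c$ is small. Hence $u$ exists for all $t>0$ and obeys the stated bound. \qed

\section{Appendix: Proof of Lemma \ref{l:psi}}

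Here $N=3$. Put $h=\mu^{-3}R$, so that $(\beta-\LL)\psi=h$. By \eqref{R}, $h$ is supported in $\{d\le2r_0\}$ and $|h|\le C/(\mu+d)$.

\medskip
{\bf Step 1. Bounds and convergence.} We have $\Delta_x\sqrt{\mu^2+r^2}\ge2/\sqrt{\mu^2+r^2}$. By \eqref{rad}, for $C_2$ large,
$$
(\beta-\LL)\big(C_2-\chi\sqrt{\mu^2+d^2}\big)\ge\frac c{\mu+\min\{d,1\}} .
$$
Lemma \ref{l:mp} gives $|\psi|\le C$, and then \eqref{pow} gives $|\psi|\le C|y|^{-\beta}$ for large $|y|$.

As a function of $x\in\R^3$, $h$ is bounded in $L^{18/7}$. By Lemma \ref{l:lap} and interior estimates, $\psi$ is bounded in $W^{2,18/7}(\{|x|<3r_0\})$. This space embeds in $C^{5/6}$, which proves the H\"older estimate. Together with interior estimates outside the tube, it also shows that the functions $\psi$ are locally equicontinuous in $\R^n$.

From now on $d=\dist(\cdot,\Sigma)$. As $\ve\to0$, the functions $h$ converge almost everywhere and in $L^2$ to
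$$
h_0=\alpha\big(\LL-\tfrac14\big)(\chi/d),
$$
where the right-hand side is computed pointwise off $\Sigma$. Every limit of the functions $\psi$ is a bounded solution of $(\frac14-\LL)\psi_0=h_0$. Such a solution is unique by Lemma \ref{l:mp}, so $\psi\to\psi_0$ locally uniformly. The function $\psi_0$ is continuous, invariant and in $W^{2,2}_{loc}$, and it tends to zero at infinity. Let $\mathfrak a$ be its value on $\Sigma$. Then $\psi(0)\to\mathfrak a$, and $\mathfrak a$ does not depend on $\Lambda$.

\medskip
{\bf Step 2. Positivity.} The function $\Gamma=\psi_0+\alpha\chi/d$ solves $\LL\Gamma=\frac14\Gamma$ off $\Sigma$. The difference
$$
\Psi=\Gamma-\alpha/d=\psi_0-\alpha(1-\chi)/d
$$
is continuous in $\R^n$, tends to zero at infinity, and equals $\mathfrak a$ on $\Sigma$. We claim that $\Psi>0$. Otherwise $\Psi$ attains a nonpositive global minimum at some point $y_0$.

Near $\Sigma$ we have $\Psi=\psi_0$. By \eqref{J} and \eqref{rad},
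$$
h_0=-\alpha\,\frac{\varkappa_0(x)}{d^3}-\frac\alpha{4d}\ge\frac\alpha{4d}-C .
$$
So $\LL\Psi=\frac14\psi_0-h_0<0$ almost everywhere near $\Sigma$. The strong maximum principle for weak supersolutions excludes $y_0\in\Sigma$.

Hence $d_0=d(y_0)>0$. Since $d$ need not be smooth at $y_0$, we use a support function, as in \cite{cal}. Let $q_0\in\Sigma$ be a nearest point, and write $y_0=q_0+d_0\nu$. Write $y-y_0=y'+y''$, with $y'$ tangent and $y''$ normal to $\Sigma$ at $q_0$, and define
$$
\tilde d(y)=\big|y-\exp^\Sigma_{q_0}(y')\big| .
$$
This function is smooth near $y_0$, and $\tilde d\ge d$ with equality at $y_0$. Moreover,
$$
\tilde d(y)=|d_0\nu+y''|-\tfrac12\,\nu\cdot A(y',y')+O(|y-y_0|^3).
$$
At $y_0$ we therefore have $\nabla\tilde d=\nu$ and, by the self-shrinker equation,
$$
\LL\tilde d=\frac2{d_0}-\frac{d_0}2-\nu\cdot\Big({\bf H}+\frac{q_0}2\Big)=\frac2{d_0}-\frac{d_0}2,\qquad\text{so that}\qquad \LL\big(1/\tilde d\,\big)=\frac1{2d_0} .
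$$
The smooth function $\Gamma-\alpha/\tilde d$ lies above $\Psi$ and touches it at $y_0$, so it has a minimum there. Consequently
$$
0\le\LL\big(\Gamma-\alpha/\tilde d\,\big)(y_0)=\frac14\Psi(y_0)-\frac\alpha{4d_0}<0 ,
$$
which is a contradiction. Thus $\mathfrak a>0$. \qed

\begin{thebibliography}{99}

\bibitem{be} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{bq} C. Budd, Y.-W. Qi, \emph{The existence of bounded solutions of a semilinear elliptic equation}, J. Differential Equations 82 (1989), 207--218.

\bibitem{cal} E. Calabi, \emph{An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. 25 (1958), 45--56.

\bibitem{crs} C. Collot, P. Rapha\"el, J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. 260 (2019).

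\bibitem{dpv} J. D\'avila, A. Pistoia, G. Vaira, \emph{Bubbling solutions for supercritical problems on manifolds}, J. Math. Pures Appl. 103 (2015), 1410--1440.

\bibitem{dfm} M. del Pino, P. Felmer, M. Musso, \emph{Two-bubble solutions in the super-critical Bahri--Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003), 113--145.

\bibitem{dlmwz} M. del Pino, C.-C. Lai, M. Musso, J. Wei, Y. Zhou, \emph{New type II finite time blow-up for the energy supercritical heat equation}, preprint (2020).

\bibitem{dmm} M. del Pino, F. Mahmoudi, M. Musso, \emph{Bubbling on boundary submanifolds for the Lin--Ni--Takagi problem at higher critical exponents}, J. Eur. Math. Soc. 16 (2014), 1687--1748.

\bibitem{dmpa} M. del Pino, M. Musso, F. Pacard, \emph{Bubbling along boundary geodesics near the second critical exponent}, J. Eur. Math. Soc. 12 (2010), 1553--1605.

\bibitem{dmw} M. del Pino, M. Musso, J. Wei, \emph{Geometry driven type II higher dimensional blow-up for the critical heat equation}, J. Funct. Anal. 280 (2021).

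\bibitem{demm} S. Deng, F. Mahmoudi, M. Musso, \emph{Concentration on minimal submanifolds for a Yamabe-type problem}, Comm. Partial Differential Equations 41 (2016), 1379--1425.

\bibitem{fy} M. Fila, E. Yanagida, \emph{Homoclinic and heteroclinic orbits for a semilinear parabolic equation}, Tohoku Math. J. 63 (2011), 561--579.

\bibitem{gmp} M. Ghimenti, A. M. Micheletti, A. Pistoia, \emph{Blow-up solutions concentrated along minimal submanifolds for some supercritical elliptic problems on Riemannian manifolds}, J. Fixed Point Theory Appl. 14 (2013), 503--525.

\bibitem{gk} Y. Giga, R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985), 297--319.

\bibitem{lepin} L. A. Lepin, \emph{Self-similar solutions of a semilinear heat equation}, Mat. Model. 2 (1990), 63--74.

\bibitem{mrs} F. Merle, P. Rapha\"el, J. Szeftel, \emph{On strongly anisotropic type I blowup}, Int. Math. Res. Not. (2020), 541--606.

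\bibitem{miz} N. Mizoguchi, \emph{Nonexistence of backward self-similar blowup solutions to a supercritical semilinear heat equation}, J. Funct. Anal. 257 (2009), 2911--2937.

\bibitem{pq1} P. Pol\'a\v cik, P. Quittner, \emph{On the multiplicity of self-similar solutions of the semilinear heat equation}, Nonlinear Anal. 191 (2020).

\bibitem{pq2} P. Pol\'a\v cik, P. Quittner, \emph{Entire and ancient solutions of a supercritical semilinear heat equation}, Discrete Contin. Dyn. Syst. 41 (2021), 413--438.

\bibitem{rey} O. Rey, \emph{The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990), 1--52.

\bibitem{troy} W. C. Troy, \emph{The existence of bounded solutions of a semilinear heat equation}, SIAM J. Math. Anal. 18 (1987), 332--336.

\bibitem{www} K. Wang, J. Wei, K. Wu, \emph{$F$-stability, entropy and energy gap for supercritical Fujita equation}, preprint (2024).

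\end{thebibliography}

\end{document}
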